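\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Rmk}[equation]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\br}{\mathbb{R}}
\newcommand{\G}{\Gamma}
\newcommand{\ba}{\backslash}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\sur}{\operatorname{sur}}
\newcommand{\supp}{\operatorname{supp}}
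\newcommand{\SL}{\operatorname{SL}}
\newcommand{\step}[1]{\vskip 5pt\noindent\underline{Step #1}:}

\begin{document}

\title[Poisson statistics for lattice orbits]{Poisson statistics for orbits of higher rank lattices on the Furstenberg boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be a lattice acting on an irreducible symmetric space $X$ of noncompact type and rank at least two. Gorodnik and Oh showed that the directions from a point $o\in X$ to the points of an orbit $\G y$ in a large ball become equidistributed in the Furstenberg boundary. We find their distribution at the smallest scale, in boxes which contain a bounded number of them on average. For every $\G$, every $o$ and every $y$, the limit is a Poisson process, in contrast with rank one. In type $A_2$ the boxes have the canonical shape, that of the shadow of a distant ball. In all other types their shapes range over an open set which has the canonical shape in its closure. The proof rests on a parallax lemma and on a sharp upper bound for lattice points in exponentially thin sets.
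\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

Let $\G$ be a lattice acting on the hyperbolic plane, and let $o$ and $y$ be two points of the plane. Seen from $o$, the $n_T$ points of $\G y$ within distance $T$ determine $n_T$ points on the circle of directions, to which we give length one. As $T\to\infty$:
\begin{itemize}
\item[A.] The proportion of these directions lying in a fixed arc tends to the length of the arc.
\item[B.] The number of directions in a randomly placed arc of length $s/n_T$ has a limit law. It is the law of the number of points that a random translate of $\G y$ has in a certain cuspidal region.
\item[C.] For cocompact $\G$ and large $s$, the limiting probability that this arc is empty is zero. In particular, the limit is not the Poisson law which independent random directions would produce.
\end{itemize}
Statement (A) is due to Nicholls \cite{Ni}. Statements (B) and (C) were proved by Marklof and Vinogradov \cite{MV} for real hyperbolic spaces of any dimension; for the pair correlation see \cite{BPZ,KK,RS}.

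Gorodnik and Oh \cite{GO} extended (A) to all symmetric spaces of noncompact type. We prove an analog of (B) in higher rank, and show that there the conclusion of (C) is reversed: the limit is a Poisson process, whatever the lattice and the two points are.

\vskip 5pt
Throughout the paper we use the following notation:
\begin{itemize}
\item $G$ -- a connected simple Lie group with finite center, of real rank $r\ge2$;
\item $X=G/K$ -- its symmetric space, with an invariant Riemannian metric $d$, where $K$ is the stabilizer of an arbitrary point $o\in X$;
\item $\G$ -- any lattice in $G$, and $y$ -- any point of $X$;
\item $G=KA^+K$ -- a Cartan decomposition, $\fa=\log A$, and $M$ -- the centralizer of $A$ in $K$;
\item $\Phi^+$ -- the positive restricted roots, $m_\chi=\dim\fg_\chi$, and $2\rho=\sum_{\chi\in\Phi^+}m_\chi\chi$;
\item $U=\exp\bigoplus_{\chi\in\Phi^+}\fg_\chi$, $\;\fn=\bigoplus_{\chi\in\Phi^+}\fg_{-\chi}$, $\;N=\exp\fn$, and $P=MAU$;
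\item $v$ -- the unit vector of $\fa$ on which $2\rho$ is largest, $\delta=2\rho(v)$, and $\fa_0=v^\perp=\ker\rho$.
\end{itemize}
Write $p\in X$ as $p=k\exp(\kappa(p))o$ with $k\in K$ and $\kappa(p)\in\fa^+$. The \emph{direction} of $p$ is the point $\theta(p)=kP$ of the Furstenberg boundary $G/P$. (If $\kappa(p)$ lies on a wall, any choice of $k$ may be made.) Let $B_T$ be the ball of radius $T$ about $o$ and $n_T=\#(\G y\cap B_T)$. By \cite{GO}, the directions of the points of $\G y\cap B_T$ become equidistributed with respect to the $K$-invariant probability measure $\nu$ on $G/P$.

Near $kP$ we use the chart $\xi\mapsto k\exp(\xi)P$, $\xi\in\fn$. We normalize the Lebesgue measure $|\cdot|$ on $\fn$ so that this chart has Jacobian one at $0$ with respect to $\nu$. Given positive \emph{weights} $\omega_\chi$, $\chi\in\Phi^+$, with $\sum m_\chi\omega_\chi=\delta$, let $D_T$ be the linear map of $\fn$ defined by
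$$
D_T\xi=n_T^{-\omega_\chi/\delta}\,\xi\qquad\text{for }\xi\in\fg_{-\chi}.
$$
Then $\det D_T=1/n_T$, so the box $k\exp(D_T\Omega)P$ contains about $|\Omega|$ directions on average. The \emph{canonical} weights $\omega_\chi=\chi(v)$ describe the shape of the shadow of a unit ball about $\exp(Tv)o$.

Let $\beta$ be the highest root, $\Phi_0$ the set of positive roots orthogonal to $\beta$, and $\Phi_1=\Phi^+-(\Phi_0\cup\{\beta\})$. The set $\Phi_0$ is empty only in type $A_2$. We call the weights \emph{admissible} in the following two cases.
\begin{itemize}
\item[I.] The root system is not $A_2$, and for some $0<b<\e_0$ and $0<\eta<\e_0b$,
\begin{align*}
|\omega_\chi-\chi(v)-\eta|&<\eta/10\quad\text{for }\chi\in\Phi_0,\\
|\omega_\chi-\chi(v)-b|&<\eta/10\quad\text{for }\chi\in\Phi_1.
\end{align*}
Here $\e_0>0$ is a constant depending only on $(X,d)$. The weights, $b$ and $\eta$ are allowed to vary with $T$, provided that $\eta\sqrt T\to\infty$.
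\item[II.] The root system is $A_2$, and the weights are canonical.
\end{itemize}
In case I the constant admissible weights form a nonempty open set with the canonical weights in its closure, and variable admissible weights may converge to the canonical ones. Case II consists of the groups locally isomorphic to $\SL_3(\br)$, $\SL_3(\mathbb C)$, $\SL_3(\mathbb H)$ and $E_{6(-26)}$.

\begin{Thm}\label{main0}
Suppose that the weights are admissible. Let $\lambda$ be an absolutely continuous probability measure on $K$, and let $\Omega_1,\dots,\Omega_l\subset\fn$ be disjoint bounded Borel sets with boundaries of measure zero. Put
$$
\mathcal N_{T}(k,\Omega_i)=\#\{p\in\G y\cap B_T:\ \theta(p)\in k\exp(D_T\Omega_i)P\}.
$$
Then for all integers $j_1,\dots,j_l\ge0$,
$$
\lim_{T\to\infty}\lambda\{k:\ \mathcal N_T(k,\Omega_i)=j_i\text{ for all }i\}=\prod_{i=1}^l e^{-|\Omega_i|}\frac{|\Omega_i|^{j_i}}{j_i!}.
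$$
\end{Thm}

The point set is deterministic, and only the position of the box is random. No arithmetic or Diophantine assumption is made on $o$ or $y$.

Theorem \ref{main0} follows from a stronger statement which also records the Cartan projection. Let $\cZ=\fn\times\br\times\fa_0$, with the measure
$$
d\Lambda(\xi,\tau,\sigma)=c_0\,e^{\delta\tau}\,d\xi\,d\tau\,d\sigma,\qquad c_0=\delta\,(\delta/2\pi)^{(r-1)/2}.
$$

\begin{Thm}\label{main}
Suppose that the weights are admissible, and let $k\in K$ be random with an absolutely continuous law. To each $p\in\G y$ with $k^{-1}\theta(p)\in NP/P$ assign the point $(\xi,\tau,\sigma)\in\cZ$ given by
$$
\theta(p)=k\exp(D_T\xi)P,\qquad \kappa(p)=(T+\tau)v+\sqrt T\sigma.
$$
As $T\to\infty$, the resulting point process converges in distribution to the Poisson process on $\cZ$ with intensity $\Lambda$.
\end{Thm}

In these coordinates $d(o,p)=T+\tau+|\sigma|^2/2+o(1)$. Thus in the limit the points of Theorem \ref{main0} carry independent marks: the distance to the sphere $\partial B_T$ is exponential and $\sigma$ is Gaussian. (For limit laws of the Cartan projection in sectors of fixed size, see \cite{ELO}.)

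\begin{Rmk}
Two natural cases remain open. We do not treat the exactly canonical weights outside type $A_2$; our method would need bounds for lattice points much closer to the walls of the Weyl chamber than the spectral gap provides. Nor do we treat equal weights, which correspond to round balls in $G/P$.
\end{Rmk}

\subsection{Neighbors of a lattice point}
Centering the box at the directions themselves removes all randomness from the statement. Let $\Omega\subset\fn$ be a bounded $\Ad(M)$-invariant Borel set with boundary of measure zero. For $p\in\G y\cap B_T$ with $\theta(p)=kP$, let $J_T(p)$ be the number of other points of $\G y\cap B_T$ whose directions lie in $k\exp(D_T\Omega)P$.

\begin{Cor}\label{palm}
For admissible weights and every $j\ge0$,
$$
\#\{p\in\G y\cap B_T:\ J_T(p)=j\}\sim_{T\to\infty}e^{-|\Omega|}\frac{|\Omega|^j}{j!}\cdot n_T .
$$
\end{Cor}

\subsection{Principal axes of integral quadratic forms}
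Take $\G=\SL_3(\mathbb Z)$ and $y=o=\operatorname{SO}(3)$. The orbit is the set of positive definite integral symmetric $3\times3$ matrices of determinant one. It is ordered by the sum of the squared logarithms of the eigenvalues, and $\theta(p)$ is the flag of principal axes. Theorem \ref{main0} says that the flags of the first $n$ such matrices, observed in Heisenberg boxes of size $n^{-1/4}\times n^{-1/4}\times n^{-1/2}$, behave like $n$ independent uniformly distributed flags.

\subsection{Related limit laws}
The limit laws in \cite{MV}, and those for Euclidean lattices in \cite{MS}, come from equidistribution on a homogeneous space and retain its rigidity. Directions in an affine Euclidean lattice may have Poissonian pair correlation, but their limit process is not Poisson \cite{EMV,KiM}. Poisson laws for visits of diagonal flows to shrinking targets have been deduced from multiple exponential mixing \cite{BG,DFL}. Our sets are too thin for that method, and we use only first and second moments.

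\section{Main ingredients of the proofs}\label{ingr}

\subsection{The parallax lemma}
In the upper half-plane, the isometry $z\mapsto z/(1+wz)$ sends $ih$ to approximately $wh^2+ih$ when $wh$ is small. So it shifts a point sideways by an amount which depends on its height. In higher rank, the height of a point $p$ with respect to a simple root $\alpha$ is $e^{-\alpha(\kappa(p))}$, and the logarithms of the heights of the points in one box are spread over a range of order $\sqrt T$. Hence a suitable element of $\exp\fg_\alpha$ leaves all points on one side of a given level essentially in place, and sweeps those just beyond it out of the box (Theorem \ref{parallax}). Varying the level, we can expose the configuration in many small portions, with new randomness for each. In rank one there is no such spread.

\subsection{Lattice points in thin sets}
For the second moments we have to count the lattice points in a very thin set, averaged over all rotations about another lattice point. We show that the rotations make up for the missing directions, so that the averaged function is regular on a much coarser scale (Theorem \ref{thin}). It can then be handled by the decay of matrix coefficients, following \cite{EM,GN}. The required transversality is checked with the argument behind the strong wavefront lemma of \cite{GO}.

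\subsection{Random translates of the orbit}
Let $\mu$ be the invariant probability measure on $\G\ba G$. For a compactly supported function $F$ on $X$, define functions on $\G\ba G$ by
$$
\Sigma_F(g)=\sum_{p\in\G y}F(g^{-1}p),\qquad \Pi_F(g)=\prod_{p\in\G y}\bigl(1-F(g^{-1}p)\bigr).
$$
We normalize the invariant measure $\Vol$ on $X$ so that $\int\Sigma_F\,d\mu=\int F\,d\Vol$, and we write $dg$ for the Haar measure on $G$ which projects to $\Vol$. Put $a_T=\exp(Tv)$ and $S_T=\Ad(a_T)^{-1}D_T$. The Iwasawa decomposition gives a diffeomorphism
$$
\Psi_T:\cZ\to X,\qquad \Psi_T(\xi,\tau,\sigma)=\exp(S_T\xi)\exp(\tau v+\sqrt T\sigma)\,o.
$$
For a function $f$ on $\cZ$, we set $f_T=f\circ\Psi_T^{-1}$.

\begin{Thm}\label{haar}
For admissible weights and every $f\in C_c(\cZ)$ with $0\le f\le1$,
$$
\lim_{T\to\infty}\int_{\G\ba G}\Pi_{f_T}\,d\mu=e^{-\Lambda(f)}.
$$
\end{Thm}

The probabilistic step in its proof is a form of Freedman's Poisson approximation for dependent events \cite{Fr}. To return from a random translate to the fixed point $o$, we use an ergodicity argument which goes back to Eagleson \cite{Ea}.

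\subsection{Conventions}
We may assume that $G$ is the adjoint group. Let $\fg=\fk\oplus\fp$ be the Cartan decomposition and $\vartheta$ the Cartan involution. We give $\fg$ the usual inner product, scaled so that $d(o,\exp(Y)o)=|Y|$ for $Y\in\fp$. The inverse $\Log:X\to\fp$ of $Y\mapsto\exp(Y)o$ is $1$-Lipschitz, and the $\fa^+$-valued distance $\kappa(g_1^{-1}g_2o)$ is $1$-Lipschitz in each of the points $g_1o$, $g_2o$. The orbit $\G y$ is uniformly discrete.

The letters $C,c$, and $C_i,c_i$ for $i\ge1$, denote positive constants depending only on $(X,d)$. Constants in $O(\cdot)$ and $\ll$ may also depend on $\G$, $y$ and the compact subsets of $\cZ$ under consideration. The parameter $T$ is always large.

Choose $g_y\in G$ with $g_yo=y$, and put $\cO=g_y^{-1}\G y-\{o\}$. Let
$$
\overline F(p)=\int_KF(kp)\,dk,\qquad \cR(F)=\sum_{q\in\cO}\overline F(q),
$$
where $dk$ is the probability Haar measure. Unfolding one of the two sums gives
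\begin{equation}\label{second}
\int_{\G\ba G}\Sigma_{F_1}\Sigma_{F_2}\,d\mu=\int_XF_1F_2\,d\Vol+\int_GF_1(go)\,\cR(F_2\circ g)\,dg .
\end{equation}

We will use several times the following consequence of Brouwer's theorem: if a continuous map moves the points of a Euclidean ball by at most $\e$, then its image contains the concentric ball of radius smaller by $\e$.

\section{Volume estimates}

Define the polar chart by
$$
\Upsilon_T(\xi,\tau,\sigma)=k_\xi\exp\bigl((T+\tau)v+\sqrt T\sigma\bigr)o,\qquad k_\xi\in K,\quad k_\xi P=\exp(D_T\xi)P.
$$
Since $v$ lies in the interior of $\fa^+$, this map is injective on any given compact set for large $T$.

\begin{Lem}\label{vol}
\begin{enumerate}
\item The ratio $n_T/(T^{(r-1)/2}e^{\delta T})$ has a positive finite limit.
\item The density of $\Upsilon_T^*\Vol$ converges to that of $\Lambda$, uniformly on compact sets.
\item Writing $\kappa(p)=(T+\tau)v+\sqrt T\sigma$, we have
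$$
\lim_{R\to\infty}\limsup_{T\to\infty}\frac1{n_T}\#\{p\in\G y\cap B_T:\ |\tau|+|\sigma|>R\}=0.
$$
\end{enumerate}
\end{Lem}

\begin{proof}
In polar coordinates, $\Vol$ is a multiple of $J(H)\,dH\,d\nu$, where
$$
J(H)=\prod_{\chi\in\Phi^+}\bigl(e^{\chi(H)}-e^{-\chi(H)}\bigr)^{m_\chi}.
$$
For $H=(T+\tau)v+\sqrt T\sigma\in\fa^+$ we have $J(H)\le e^{\delta(T+\tau)}$, and the ratio of the two sides tends to one for bounded $\tau$ and $\sigma$. If $|H|\le T+1$, then $\tau\le1-|\sigma|^2/4$, and $e^{\delta\tau}$ is integrable over this region. Hence, by dominated convergence, the normalized volume on $B_T$ converges in the variables $(\tau,\sigma)$ to the probability measure $c_0e^{\delta\tau}d\tau\,d\sigma$ on $\{\tau\le-|\sigma|^2/2\}$, and $\Vol(B_T)$ is asymptotic to a multiple of $T^{(r-1)/2}e^{\delta T}$ (cf.\ \cite[Sec.~5]{GO}). By \cite{EM}, $n_T\sim\Vol(B_T)$. Since $\det D_T=1/n_T$, this gives (1) and (2). The number of points of $\G y$ in a set is $\ll$ the volume of its $1$-neighborhood, so the same domination gives (3).
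\end{proof}

\section{Horospherical coordinates and the parallax lemma}

Let $s_\chi$ be the eigenvalue of $S_T$ on $\fg_{-\chi}$. In case I, Lemma \ref{vol}(1) and the relation $\sum m_\chi\omega_\chi=\delta$ give
\begin{equation}\label{sizes}
\begin{aligned}
|\log s_\chi+\eta T|&\le\eta T/10+O(\log T)&&(\chi\in\Phi_0),\\
|\log s_\chi+bT|&\le\eta T/10+O(\log T)&&(\chi\in\Phi_1),\\
0\le\log s_\beta&\le CbT .
\end{aligned}
\end{equation}
Recall that $\sqrt T=o(\eta T)$. Write $\fn=\fn_0\oplus\fn_1\oplus\fn_2$ according to the partition $\Phi^+=\Phi_0\cup\Phi_1\cup\{\beta\}$. The coroot of $\beta$ takes the values $0$, $1$, $2$ on these three sets, so this is a grading. The space $\fn_2$ commutes with $\fn$ and with $\fg_\chi$ for $\chi\in\Phi_0$. Each of $\Phi_0$ and $\Phi_1$ contains a simple root.

In case II, $S_T$ is an automorphism of $\fn$, and $T^{-C}\le s_\chi=o(1)$ for all $\chi$.

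Put $\xi*_T\xi'=S_T^{-1}\log(\exp(S_T\xi)\exp(S_T\xi'))$. In case II this product does not depend on $T$. In case I, \eqref{sizes} shows that $s_\chi s_{\chi'}/s_{\chi+\chi'}\to0$ whenever $\chi$, $\chi'$ and $\chi+\chi'$ are positive roots, so the product converges to addition, uniformly on compact sets.

For $z=(\xi,\tau,\sigma)$ in a compact set, write
$$
a=\exp(\tau v+\sqrt T\sigma),\qquad g=\exp(S_T\xi)\,a,\qquad\text{so that }\Psi_T(z)=go.
$$
Then $\|\Ad(a)^{\pm1}\|=e^{O(\sqrt T)}$. A point at distance $\e\le1$ from $go$ has the form $g\exp(\xi')a'o$ with $\xi'\in\fn$, $a'\in A$ and $|\xi'|+|\log a'|\ll\e$. Its coordinates in $\cZ$ are
\begin{equation}\label{nearby}
\bigl(\xi*_T(S_T^{-1}\Ad(a)\xi'),\ \tau+O(\e),\ \sigma+O(\e)\bigr).
\end{equation}

\begin{Lem}\label{charts}
Uniformly for $u$ in a compact subset of $U$, the maps
$$
\Psi_T^{-1}\circ a_T^{-1}ua_T\circ\Psi_T\qquad\text{and}\qquad\Psi_T^{-1}\circ a_T^{-1}u\circ\Upsilon_T
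$$
converge to the identity, uniformly on compact subsets of $\cZ$. Moreover, $\Psi_T^*\Vol$ is a constant multiple of $\Lambda$, and the constant tends to one.
\end{Lem}

\begin{proof}
Let $c_*=\min_{\chi\in\Phi^+}\chi(v)$. If $\e_0$ is small, then
\begin{equation}\label{usmall}
|\Ad(g^{-1}a_T^{-1})\log u|\le e^{O(\sqrt T)}(1+\|S_T\|)^Ce^{-c_*T}\le e^{-c_*T/2}.
\end{equation}
So $a_T^{-1}ua_T$ moves $go$ by at most $e^{-c_*T/2}$. Next, we may take $k_\xi=\exp(D_T\xi)h$, where $h\in AU$ is within $O(|D_T\xi|)$ of $e$. Since $a_Ta\in A^+$, the element $(a_Ta)^{-1}h(a_Ta)$ satisfies the same bound. Hence
$$
d(\Upsilon_T(z),a_T\Psi_T(z))\ll|D_T\xi|\ll e^{-c_*T/2}.
$$
For small $\e_0$ we also have $\|S_T^{-1}\Ad(a)\|\le e^{c_*T/4}$, and the first assertion follows from \eqref{nearby}.

In the coordinates $\exp(\zeta)\exp(H)o$, the volume is a multiple of $e^{2\rho(H)}d\zeta\,dH$. Thus $\Psi_T^*\Vol$ is a multiple of $\Lambda$. By the first assertion, the image of a ball under $\Upsilon_T$ lies between the images under $a_T\Psi_T$ of a slightly smaller and a slightly larger ball. So the constant tends to one by Lemma \ref{vol}(2).
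\end{proof}

A \emph{level} is a pair $(\alpha,t)$, where $\alpha$ is a simple root and $t\in\br$. We require $\alpha\in\Phi_0$ in case I, and $t<0$ in case II. A compact set $\cC\subset\cZ$ is \emph{above} this level if $\alpha(\sigma)>t$ on $\cC$. It is a \emph{block} at this level if $\alpha(\sigma)<t$ on $\cC$ and, in case II, also $\alpha(\sigma)>(1+\e_1)t$ on $\cC$. Here $\e_1\in(0,1/8)$ is a constant which will be fixed in Proposition \ref{pair}.

Given a level, fix a unit vector $E\in\fg_\alpha$, and put
$$
\overline E=-\vartheta E\in\fg_{-\alpha},\qquad u_w=\exp(wE),\qquad w_T=s_\alpha e^{2t\sqrt T}.
$$

\begin{Thm}[\bf The parallax lemma]\label{parallax}
Let $\cC$ be either above the level $(\alpha,t)$ or a block at this level. Uniformly for $z=(\xi,\tau,\sigma)\in\cC$ and $|w|\le w_T$,
$$
u_w\Psi_T(z)=\exp\bigl(S_T(\xi+o(1))\bigr)\exp(S_T\xi^\sharp)\exp\bigl(\tau v+\sqrt T\sigma+o(1)\bigr)o,
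$$
where $\xi^\sharp\in\fg_{-\alpha}\oplus\fg_{-2\alpha}$ satisfies
$$
\xi^\sharp=\Delta\cdot(\overline E+o(1))+o(1),\qquad\Delta=\frac{w}{w_T}\,e^{2\sqrt T(t-\alpha(\sigma))-2\tau\alpha(v)}.
$$
On a block, $d(u_w\Psi_T(z),\Psi_T(z))$ is at most $e^{-\eta T/2}$ in case I, and is $o(1)$ in case II.
\end{Thm}

\begin{proof}
In case I we have $|w|\le e^{-0.9\eta T+O(\sqrt T)}$. In case II,
\begin{equation}\label{wII}
|w|\le e^{-2|t|\sqrt T},\qquad |w|e^{-\alpha(\log a)}\ll e^{-(1-\e_1)|t|\sqrt T}.
\end{equation}
Let $\fn^\alpha=\fg_{-\alpha}\oplus\fg_{-2\alpha}$, and let $\fn'$ be the sum of the other root spaces in $\fn$. Since $\alpha$ is simple, $\fn'$ is an ideal of $\fn$ normalized by $u_w$. Write $\exp(S_T\xi)=\exp(\zeta')\exp(\zeta)$ with $\zeta'\in\fn'$ and $\zeta\in\fn^\alpha$. Both $S_T^{-1}\zeta'$ and $S_T^{-1}\zeta$ are bounded. We move $u_w$ across the three factors of $\exp(\zeta')\exp(\zeta)a$.

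\step{1} We claim that $S_T^{-1}(\Ad(u_w)\zeta'-\zeta')\to0$. In case I, $\Ad(u_w)$ preserves $\fn'\cap\fn_0$ and $\fn_1$, and it fixes $\fn_2$ pointwise. By \eqref{sizes}, the vector has norm at most $|w|e^{0.2\eta T+O(\log T)}$. In case II its norm is $\ll|w|T^C$. Both bounds tend to zero.

\step{2} In the Levi subgroup of $\alpha$, the open Bruhat cell gives
$$
u_w\exp(\zeta)=\exp(\zeta+\zeta_1)\exp(Y)\,a_1m,
$$
with $\zeta_1\in\fn^\alpha$, $Y\in\fg_\alpha\oplus\fg_{2\alpha}$, $a_1\in A$ and $m\in M$. The quantities $\zeta_1$, $Y-wE$ and $\log a_1$ are smooth in $(w,\zeta)$ near the origin, and vanish when $w=0$ or $\zeta=0$. So they are $O(|w||\zeta|)$. It follows that $S_T^{-1}\zeta_1\to0$: its norm is at most $e^{(1.1-1.8)\eta T+O(\sqrt T)}$ in case I, and is $O(|w|)$ in case II.

\step{3} The vector $Y'=\Ad(a_1a)^{-1}Y$ tends to zero. Since $Y'+\vartheta Y'\in\fk$, a first order expansion in the symmetric space of the Levi subgroup gives
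$$
\exp(Y')o=\exp(-\vartheta Y'+\zeta_2)\,a_2o,\qquad \zeta_2\in\fn^\alpha,\quad a_2\in A,\quad|\zeta_2|+|\log a_2|\ll|Y'|^2.
$$
Therefore $\exp(Y)a_1m\,ao=\exp(\zeta^\sharp)\,a_1aa_2\,o$, where $\zeta^\sharp=\Ad(a_1a)(-\vartheta Y'+\zeta_2)$. In case I,
$$
\zeta^\sharp=we^{-2\alpha(\log a)}\overline E+O\bigl((|w||\zeta|+w^2)e^{O(\sqrt T)}\bigr),
$$
and $S_T^{-1}$ of the error tends to zero as in Step 2. In case II, $\fn^\alpha=\fg_{-\alpha}$, and
$$
\zeta^\sharp=we^{-2\alpha(\log a)}\bigl(\overline E+O(|\zeta|+|w|e^{-\alpha(\log a)})\bigr),
$$
where the error is $o(1)$ by \eqref{wII}. Since $we^{-2\alpha(\log a)}=s_\alpha\Delta$, the three steps prove the formula, with $\xi^\sharp=S_T^{-1}\zeta^\sharp$.

\vskip 5pt
Finally, $d(u_wgo,go)\le|w||\Ad(g^{-1})E|$. In case I this is at most $|w|e^{O(\sqrt T)}$, because the only large component of $S_T\xi$ lies in $\fn_2$, which commutes with $E$ and $\fn$. In case II the sum of the two simple roots vanishes on $\fa_0$. Hence $\|\Ad(g^{-1})\|\ll e^{-\alpha(\log a)}$ on a block, and \eqref{wII} applies.
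\end{proof}

\section{Lattice points in thin sets}

In case II we put $\fn_0=0$. In both cases $X_0=\exp(\fn_0)Ao$ is the symmetric space of a Levi subgroup. It is totally geodesic, and its tangent space at $o$ is
$$
\fp_0=\fa\oplus\bigoplus_{\chi\in\Phi_0}\fp\cap(\fg_\chi\oplus\fg_{-\chi}).
$$
The translates $gX_0$, $g\in NA$, form an $NA$-invariant foliation of $X$, and we call them \emph{leaves}. The conditional measure of $\Vol$ on a leaf is its Riemannian volume times the exponential of a linear function of the $\fa$-coordinate.

Let $\phi(s)=s/\sinh s$. For $Y\in\fp$, consider the linear map
\begin{equation}\label{AY}
\fk\oplus\fp_0\to\fp,\qquad (Z',Z)\mapsto[Y,Z']+\phi(\ad Y)Z,
\end{equation}
and let $\sur(Y)$ be the radius of the largest ball about $0$ contained in the image of the unit ball. For $p=go$ with $g\in NA$, the number $\sur(\Log(g^{-1}o))$ measures the transversality at $p$ of the leaf and the $K$-orbit.

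\begin{Thm}\label{thin}
There is a constant $C_1$ with the following property. Let $W$ be large, and let $F,F^+\in C_c(X)$ be nonnegative. Suppose that for every $p=go\in\supp F$, $g\in NA$,
\begin{enumerate}
\item $F(p)\le F^+(p')$ for all $p'$ on the leaf of $p$ with $d(p,p')\le W^{-1}$;
\item $\sur(\Log(g^{-1}o))\ge W^{-1}$;
\item $C_1\log W\le d(o,p)\le W$.
\end{enumerate}
Then $\cR(F)\le(1+O(W^{-1}))\int_XF^+\,d\Vol$.
\end{Thm}

Nothing is assumed about the behavior of $F$ across the leaves. The proof uses the following lemma.

\begin{Lem}\label{hess}
The second covariant derivative of $\Log$ is bounded on $X$.
\end{Lem}

\begin{proof}
Let $p(s)=g\exp(sZ)o$ be a geodesic and $B=2\ad Z$. Then
$$
Q(s):=\exp(2\ad\Log p(s))=\Ad(g)e^{sB}\Ad(g)^*.
$$
Put $V=(Q+x)^{-1}$ for $x>0$. Differentiating the formula $\log Q=\int_0^\infty((1+x)^{-1}-V)\,dx$ twice, we get
$$
(\log Q)''=\int_0^\infty V(Q''-2Q'VQ')V\,dx.
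$$
As symmetric operators, $0\le Q'VQ'\le Q'Q^{-1}Q'=Q''\le\|B\|^2Q$. Since $\int_0^\infty VQV\,dx$ is the identity, $\|(\log Q)''\|\le\|B\|^2$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thin}]
Put $\e=W^{-10}$.

\step{1} We claim that for all $Y,Y_1\in\fp$ with $|Y_1|\le\e$,
\begin{equation}\label{harnack}
\overline F(\exp(Y)o)\le(1+O(W^{-3}))\,\overline{F^+}(\exp(Y+Y_1)o).
\end{equation}
Define $\Theta:K\times X\to\fp$ by $\Theta(k,p)=\Ad(k)\Log p$. Let $L$ be the restriction of $d\Theta$ to the directions tangent to $K$ and to the leaves. If $p=go$ with $g\in NA$ and $Y_0=\Log(g^{-1}o)$, then $g\in K\exp(-Y_0)$. By the formula for the differential of the exponential map, $L$ agrees at $(k,p)$ with the map \eqref{AY} for $Y_0$, up to isometries of the source and the target.

By Lemma \ref{hess} and (3), $L$ and its covariant derivative along $K\times(\text{leaf})$ are $O(W)$ near $K\times\supp F$. Hence, by (2), we have $LL^*\ge(2W)^{-2}$ at all points within leafwise distance $W^{-3}$ of $K\times\supp F$. At such points the vector field $\mathcal V=L^*(LL^*)^{-1}Y_1$ satisfies
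$$
d\Theta(\mathcal V)=Y_1,\qquad|\mathcal V|\le2W\e,\qquad|\operatorname{div}\mathcal V|\ll W^7\e,
$$
where the divergence is taken with respect to $dk\,d\Vol$. So its time one flow $\psi$ is defined on $K\times\supp F$. It is injective, moves points along $K\times(\text{leaf})$ by less than $W^{-3}$, has Jacobian $1+O(W^{-3})$, and satisfies $\Theta\circ\psi=\Theta+Y_1$. By (1), for every Borel set $\mathcal B\subset\fp$,
$$
\int_{\Theta^{-1}(\mathcal B)}F\,dk\,d\Vol\le(1+O(W^{-3}))\int_{\Theta^{-1}(\mathcal B+Y_1)}F^+\,dk\,d\Vol .
$$
The left side equals $\int_{\mathcal B}\overline F(\exp(Y)o)j(Y)\,dY$, where $j$ is the Jacobian of the exponential map, and similarly for the right side. The function $\log j$ is Lipschitz, and $\overline F$, $\overline{F^+}$ are continuous. Shrinking $\mathcal B$ to a point gives \eqref{harnack}.

\step{2} Let $F'$ be equal to $\overline{F^+}$ where $d(o,\cdot)\ge C_1\log W-1$, and to zero elsewhere. Let $\varphi$ be the indicator function of the ball of radius $\e/2$ about $o$, divided by its volume. We estimate
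$$
I=\int_GF'(ho)\int_{\G\ba G}\Sigma_\varphi(g)\Sigma_\varphi(gh)\,d\mu(g)\,dh
$$
from both sides. By \eqref{second},
$$
I\ge\sum_{q\in\cO}\int_G\int_GF'(ho)\,\varphi(go)\,\varphi(h^{-1}gq)\,dh\,dg.
$$
Where $\varphi(go)\varphi(h^{-1}gq)\ne0$, we have $|\kappa(ho)-\kappa(q)|\le\e$. So \eqref{harnack} gives $\cR(F)\le(1+O(W^{-3}))I$.

On the other hand, $\Sigma_\varphi$ is $K$-invariant and has mean one. Since the orbit is uniformly discrete, $\|\Sigma_\varphi\|_2^2=\int\varphi^2\,d\Vol\ll\e^{-\dim X}$. In a unitary representation $\pi$ of $G$ without invariant vectors, every $K$-invariant unit vector $\mathbf v$ satisfies $|\langle\pi(h)\mathbf v,\mathbf v\rangle|\le Ce^{-c\,d(o,ho)}$ (see \cite{Co,Oh}). Therefore
$$
I\le\bigl(1+O(W^{10\dim X-cC_1})\bigr)\int_XF^+\,d\Vol,
$$
and it remains to take $C_1=(10\dim X+1)/c$.
\end{proof}

The next lemma will supply hypothesis (2).

\begin{Lem}\label{transv}
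Let $\beta'$ be the highest root in case I, and a simple root in case II. There is a constant $C_2$ with the following property. Let $q=\exp(\zeta)\exp(H)o$, where $\zeta\in\fg_{-\beta'}$, $H\in\fa$ and $d(o,q)\ge C_2(1+|H|)$. Let $\e$ be small, $x\in\fg$, $|x|\le\e$, and $d(q',\exp(x)q)\le\e$. Then
$$
\sur(\Log q')\ge e^{-C_2|H|}-O\bigl(\e+e^{-d(o,q)/C_2}\bigr).
$$
In case II, $e^{-C_2|H|}$ can be replaced by $1$.
\end{Lem}

\begin{proof}
The function $\phi$ is Lipschitz on $\br$, hence also on symmetric operators with the Hilbert--Schmidt norm. So $\sur$ is Lipschitz. Since $\|\phi(\ad Y)\|\le1$, we also have
$$
\sur(\Ad(k)Y)\ge\sur(Y)-\|\Ad(k)-1\|\qquad\text{for }k\in K.
$$

Write $q=k_1a_1o$ with $k_1\in K$ and $a_1\in A^+$. By the Iwasawa decomposition, $k_1^{-1}\exp(x)k_1=k_2h$, where $k_2\in K$ and $h\in AU$ are within $O(\e)$ of $e$. Then
$$
\exp(x)q=(k_1k_2k_1^{-1})\cdot k_1a_1(a_1^{-1}ha_1)o,
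$$
and $a_1^{-1}ha_1$ is within $O(\e)$ of $e$. Since $\Log$ is $1$-Lipschitz and $K$-equivariant, it follows that $\sur(\Log q')\ge\sur(\Log q)-O(\e)$.

As $2\beta'$ is not a root, $q$ lies in the totally geodesic product of the real hyperbolic space of $\beta'$ and the flat $\exp(\ker\beta')o$. We have $d(o,q)\le C\log(2+|\zeta|)+|H|$, so $|\zeta|\ge e^{d(o,q)/C_2}$ for large $C_2$. In the upper half-space model, $\exp(\zeta)$ is a horizontal translation, and the geodesic from $o$ to the hyperbolic component of $q$ leaves $o$ at an angle $O(1/|\zeta|)$ with the vertical. Hence $\Log q=\Ad(k)Y$, where $\|\Ad(k)-1\|\ll1/|\zeta|$, and $Y\in\fa$ has the same projection to $\ker\beta'$ as $H$.

The positive roots outside $\Phi_0$ are not orthogonal to $\beta'$. Since $|Y|\ge C_2(1+|H|)$, they satisfy $|\chi(Y)|\ge1$ for large $C_2$. For $\chi\in\Phi_0$ we have $\phi(\chi(Y))=\phi(\chi(H))\ge e^{-|\chi(H)|}$. As $Y\in\fa$, the map \eqref{AY} respects the root space decomposition. Thus $\sur(Y)\ge e^{-C_2|H|}$, and $\sur(Y)\ge1$ if $\Phi_0$ is empty.
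\end{proof}

Near $o$ a crude bound is enough. For a simple root $\chi$ and $p=nao$ with $n\in N$, $a\in A$, let $x_\chi(p)$ be the $\fg_{-\chi}$-component of $\log n$. It depends additively on $n$.

\begin{Lem}\label{near}
There are constants $C_3,c_3$ such that the following holds. If $0\le F\le1$, and $F$ vanishes outside the set $\{p:\ d(o,p)\le R,\ |x_\chi(p)|\le\e\}$, then $\cR(F)\ll e^{C_3R}\e^{c_3}$.
\end{Lem}

\begin{proof}
Identify $p=go$ with $Q=\Ad(g)\Ad(g)^*$. Then $X$ is a closed semialgebraic set of matrices. In a suitable orthonormal basis, $\Ad(N)$ is lower unitriangular and $\Ad(A)$ is diagonal. By the Cholesky formulas, $x_\chi$ is a rational function of $Q$ whose denominators are leading principal minors. So the product $\mathcal P$ of $|x_\chi|^2$ and suitable powers of these minors is a polynomial in $Q$.

If $q\ne o$, then $k\mapsto\mathcal P(kq)$ is not identically zero. Indeed, the Weyl group acts irreducibly on $\fa$, so $Kq$ contains a point $\exp(H)o$ with $\chi(H)\ne0$. The maximal compact subgroup of the rank one group of $\chi$ is transitive on spheres, so it moves this point to one with $x_\chi\ne0$.

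A continuous semialgebraic function on a closed semialgebraic set grows at most polynomially \cite[Prop.~2.6.2]{BCR}. Applying this to $1/\max_k|\mathcal P(kq)|$ away from $o$, we obtain
$$
\max_{k\in K}|\mathcal P(kq)|\gg e^{-Cd(o,q)}\qquad\text{for }q\in\cO.
$$
The functions $k\mapsto\mathcal P(kq)$ lie in a fixed finite dimensional space of analytic functions on the connected group $K$. For nonzero $\psi$ in such a space, the set $\{|\psi|\le s\max|\psi|\}$ has measure at most $Cs^c$; this follows from \cite[Prop.~3.4]{KM} and compactness. Hence $\overline F(q)\ll e^{CR}\e^{c}$ for $q\in\cO$. There are $O(e^{CR})$ points of $\cO$ within distance $R$ of $o$, and the lemma follows.
\end{proof}

\section{Poisson limit for random translates}

\begin{Prop}\label{pair}
Suppose that $\e_0$ and $\e_1$ are small enough. Let $f\in C_c(\cZ)$, $0\le f\le1$, be supported in a block at the level $(\alpha,t)$. Then uniformly for $|w|\le w_T$ and for $g_0\in G$ with $g_0o\in u_w\supp f_T$,
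$$
\cR(f_T\circ g_0)\le\Lambda(f)+o(1).
$$
\end{Prop}

\begin{proof}
We may take $g_0=n_0a_0\in NA$. Let $g_0o=u_wgo$, where $g=na\in NA$ and $go\in\supp f_T$. Let $p'=g'o$, with $g'=n'a'\in NA$, be any point of $\supp f_T$. In case I put $\beta'=\beta$. In case II let $\beta'$ be the simple root other than $\alpha$.

\step{1} We describe the relative position of the two points. Factor $n'^{-1}n$ as $\exp(\tilde x)\exp(\tilde\zeta)$, where $\tilde\zeta\in\fg_{-\beta'}$ and $\tilde x$ lies in the sum of the other root spaces of $\fn$. Conjugating by $a'$, we get
$$
g'^{-1}go=\exp(x)\exp(\zeta)\exp(H)o,
$$
where $x=\Ad(a')^{-1}\tilde x$, $\zeta\in\fg_{-\beta'}$ and $H=\log(a'^{-1}a)$.

In case I, $|x|\le e^{-\eta T/2}$ by \eqref{sizes}, and $|H|=O(\sqrt T)$. Here we put $W=e^{2\eta T}$.

In case II, $\tilde x=o(1)$, and the roots $\alpha$ and $\alpha+\beta'$ are bounded above on $\log a'$. So $x=o(1)$. Since $\fa_0$ is a line, $|H|\le C_4\e_1|t|\sqrt T+O(1)$. Here we put $W=\exp(2C_4\e_1|t|\sqrt T)$.

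In both cases $\log W\ge1+|H|$ and $d(g_0o,p')=O(T)\le W$. Let $R=(C_1+2C_2)\log W$. Using a continuous cutoff, write $f_T\circ g_0=F_1+F_2$ with $F_i\ge0$, where $F_1$ is supported in $\{d(o,\cdot)\le R+1\}$ and $F_2$ in $\{d(o,\cdot)\ge R\}$.

\step{2} We claim that $\cR(F_1)\to0$. For a simple root $\chi$,
$$
x_\chi(g_0^{-1}p')=e^{\chi(\log a_0)}\bigl(x_\chi(p')-x_\chi(g_0o)\bigr),
$$
and the coordinates of $g_0o$ are given by Theorem \ref{parallax}. In case I take $\chi\in\Phi_1$. Then the norm of this vector is at most $s_\chi e^{O(\sqrt T)}\le e^{-bT/2}$. In case II take $\chi=\alpha$. Since $|\Delta|\ll e^{2\e_1|t|\sqrt T}$, the norm is $\ll e^{-(1-2\e_1)|t|\sqrt T}$, hence at most $e^{-|t|\sqrt T/2}$. By Lemma \ref{near},
$$
\cR(F_1)\ll
\begin{cases}
\exp(C\eta T-c_3bT/2)&\text{in case I},\\
\exp\bigl((C\e_1-c_3/2)|t|\sqrt T\bigr)&\text{in case II}.
\end{cases}
$$
Since $\eta<\e_0b$, the claim holds once $\e_0$ and $\e_1$ are small in terms of $(X,d)$.

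\step{3} We apply Theorem \ref{thin} to $F_2$. Fix $\e>0$, let $f^+(z)=\max_{|z'-z|\le\e}f(z')$, and put $F^+=f^+_T\circ g_0$. Hypothesis (3) holds by Step 1.

The element $g_0$ permutes the leaves. If $p'$ moves along its leaf by at most $W^{-1}$, then its coordinates change as in \eqref{nearby}, with $\xi'\in\fn_0$ and $|\xi'|\ll W^{-1}$. In case I, $|S_T^{-1}\Ad(a')\xi'|\le e^{(1.1-2)\eta T+O(\sqrt T)}$, and in case II, $\xi'=0$. So the coordinates change by $o(1)$, which gives (1).

At the point $g_0^{-1}p'$, hypothesis (2) concerns $\sur(\Log q')$ for $q'=g'^{-1}g_0o$. The distance from $q'$ to $g'^{-1}go$ is $d(u_wgo,go)$, which is bounded in Theorem \ref{parallax}. If $g_0^{-1}p'\in\supp F_2$, then $d(o,q')\ge R$, and Lemma \ref{transv} applies by Step 1. It gives
$$
\sur(\Log q')\ge
\begin{cases}
e^{-O(\sqrt T)}-O(e^{-\eta T/2})&\text{in case I},\\
1-o(1)&\text{in case II}.
\end{cases}
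$$
Both bounds exceed $W^{-1}$. Hence $\cR(F_2)\le\Lambda(f^+)+o(1)$, by Theorem \ref{thin} and Lemma \ref{charts}. Letting $\e\to0$ finishes the proof.
\end{proof}

\begin{Cor}\label{moments}
For $f$ as in Proposition \ref{pair},
\begin{enumerate}
\item $\|\Sigma_{f_T}\|_2=O(1)$ and $\|\Pi_{f_T}-1+\Sigma_{f_T}\|_1\le\Lambda(f)^2+o(1)$;
\item the function $g\mapsto w_T^{-1}\int_0^{w_T}\Sigma_{f_T}(gu_w)\,dw$ converges in $L^2(\mu)$ to the constant $\Lambda(f)$.
\end{enumerate}
\end{Cor}

\begin{proof}
By \eqref{second} and Proposition \ref{pair}, uniformly for $|w|\le w_T$,
\begin{equation}\label{corr}
\int\Sigma_{f_T}(gu_w)\Sigma_{f_T}(g)\,d\mu(g)\le\int_Xf_T\cdot(f_T\circ u_w)\,d\Vol+\Lambda(f)^2+o(1).
\end{equation}
Part (1) follows from the case $w=0$ and the elementary inequality
$$
0\le\Pi_F-1+\Sigma_F\le\Sigma_F^2-\Sigma_{F^2}\qquad(0\le F\le1).
$$
On the block, $t-\alpha(\sigma)$ has a positive lower bound. So if $|w|\ge w_T/T$, then $|\Delta|\to\infty$ in Theorem \ref{parallax}, and $u_w$ moves $\supp f_T$ off itself. The first term on the right of \eqref{corr} is then zero, and it is always $O(1)$. Hence the function in (2) has second moment at most $\Lambda(f)^2+o(1)$. Its mean is $\Lambda(f)+o(1)$.
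\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{haar}]
For functions with values in $[0,1]$, we have $|\Pi_F-\Pi_{F'}|\le\Sigma_{|F-F'|}$. Therefore
\begin{equation}\label{lip}
\|\Pi_F-\Pi_{F'}\|_1\le\int_X|F-F'|\,d\Vol .
\end{equation}

\step{1} Fix $\e>0$. We claim that there are $f_1,\dots,f_m\in C_c(\cZ)$, with disjoint supports and $0\le f_j\le f$, and levels $(\alpha_j,t_j)$ such that:
\begin{itemize}
\item $\Lambda(f-\sum_j f_j)<\e$, and $\Lambda(f_j)<\e$ for all $j$;
\item $\supp f_j$ is a block at $(\alpha_j,t_j)$, and $\supp f_i$ is above $(\alpha_j,t_j)$ for $i<j$.
\end{itemize}
No simple root vanishes on $\fa_0$. In case I, fix a simple root $\alpha\in\Phi_0$. Multiply $f$ by cutoff functions of $\alpha(\sigma)$ supported in short disjoint intervals, and list the intervals in decreasing order. In case II, the two simple roots are opposite on $\fa_0$. Discard a small neighborhood of $\sigma=0$, and cut the rest by intervals which are short compared with their distance from $0$. List first the pieces on which the first simple root is negative, by increasing $|\sigma|$, and then in the same way those on which the second one is negative. Take for $\alpha_j$ the simple root which is negative on the piece. In both cases, choose $t_j$ slightly larger than the maximum of $\alpha_j(\sigma)$ on the $j$-th piece.

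\step{2} Put $\Sigma_j=\Sigma_{(f_j)_T}$, $\;Q_j=\prod_{i\le j}\Pi_{(f_i)_T}$ and $\Lambda_j=\Lambda(f_j)$. We claim that
\begin{equation}\label{indep}
\int Q_{j-1}\Sigma_j\,d\mu=\Lambda_j\int Q_{j-1}\,d\mu+o(1).
\end{equation}
Let $u_w$ and $w_T$ correspond to the $j$-th level, and let $i<j$. On $\supp f_i$ we have $\Delta\to0$. So by Theorem \ref{parallax}, $(f_i)_T\circ u_w-(f_i)_T\to0$ on $\supp(f_i)_T$, uniformly for $|w|\le w_T$. The two functions are nonnegative and have the same integral, so their difference tends to zero in $L^1(X)$. By \eqref{lip}, $Q_{j-1}(\cdot\,u_w)-Q_{j-1}\to0$ in $L^1(\mu)$, and hence in $L^2(\mu)$. By the invariance of $\mu$ and Corollary \ref{moments}(1),
$$
\int Q_{j-1}\Sigma_j\,d\mu=\int Q_{j-1}(gu_w)\Sigma_j(gu_w)\,d\mu=\int Q_{j-1}(g)\Sigma_j(gu_w)\,d\mu+o(1).
$$
Averaging over $0\le w\le w_T$ and using Corollary \ref{moments}(2), we obtain \eqref{indep}.

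\step{3} By \eqref{indep} and Corollary \ref{moments}(1),
$$
\Bigl|\int Q_j\,d\mu-e^{-\Lambda_j}\int Q_{j-1}\,d\mu\Bigr|\le2\Lambda_j^2+o(1).
$$
So $\int Q_m\,d\mu$ differs from $\exp(-\sum_j\Lambda_j)$ by at most $2\e\Lambda(f)+o(1)$. The supports are disjoint, so $Q_m=\Pi_{(\sum f_j)_T}$. By \eqref{lip},
$$
\limsup_{T\to\infty}\Bigl|\int\Pi_{f_T}\,d\mu-e^{-\Lambda(f)}\Bigr|\le2\e\Lambda(f)+2\e .
$$
Since $\e$ is arbitrary, the theorem follows.
\end{proof}

\section{Distribution of lattice points in small sectors}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Let $\lambda$ be the law of $k$. Convergence in distribution of point processes is equivalent to convergence of their Laplace functionals \cite[Thm.~4.11]{Ka}. So it suffices to show that for $f\in C_c(\cZ)$ with $0\le f\le1$,
\begin{equation}\label{goal}
\lim_{T\to\infty}\int_K\Pi_{f\circ\Upsilon_T^{-1}}(k)\,d\lambda(k)=e^{-\Lambda(f)}.
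\end{equation}
Here $\Upsilon_T$ is restricted to a large ball containing $\supp f$, and $f\circ\Upsilon_T^{-1}$ is extended by zero.

\step{1} Put $H^f_T(g)=\Pi_{f_T}(ga_T)$. We claim that $\int H_T^f\,d\mu'\to e^{-\Lambda(f)}$ for every absolutely continuous probability measure $\mu'$ on $\G\ba G$. For fixed $u\in U$, Lemma \ref{charts} and \eqref{lip} give $\|H_T^f(\cdot\,u)-H_T^f\|_1\to0$. So every weak-$*$ limit point of $H_T^f$ in $L^\infty(\mu)$ is $U$-invariant. It is constant by Moore's ergodicity theorem, and the constant is $e^{-\Lambda(f)}$ by Theorem \ref{haar}.

\step{2} Fix $\e>0$, and let $f^+(z)$ and $f^-(z)$ be the maximum and the minimum of $f$ on the closed $\e$-ball about $z$. An element $a'=\exp(\tau'v+\sigma')$ of $A$, with $\sigma'\in\fa_0$, acts by
$$
a'\Psi_T(\xi,\tau,\sigma)=\Psi_T\bigl(\Ad(a')\xi,\ \tau+\tau',\ \sigma+\sigma'/\sqrt T\bigr).
$$
Together with Lemma \ref{charts}, this gives a neighborhood $\mathcal U$ of $e$ in $AU$ such that for $h\in\mathcal U$ and large $T$, the map $\Psi_T^{-1}\circ a_T^{-1}h^{-1}\circ\Upsilon_T$ moves the points of our large ball by at most $\e$. In particular, its image contains $\supp f$. Hence
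$$
f_T^-\circ(ha_T)^{-1}\le f\circ\Upsilon_T^{-1}\le f_T^+\circ(ha_T)^{-1}\quad\text{on }X,
$$
and therefore
$$
H_T^{f^+}(kh)\le\Pi_{f\circ\Upsilon_T^{-1}}(k)\le H_T^{f^-}(kh)\qquad(k\in K,\ h\in\mathcal U).
$$
Let $h$ be independent of $k$ and distributed on $\mathcal U$ according to a Haar measure. By the Iwasawa decomposition, the law of $\G kh$ is absolutely continuous. By Step 1, all limit points of the integral in \eqref{goal} lie between $e^{-\Lambda(f^+)}$ and $e^{-\Lambda(f^-)}$. Letting $\e\to0$ proves \eqref{goal}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main0}]
Approximating $\lambda$ in total variation, we may assume that its density is bounded. Fix $R>0$. For points with $|\tau|+|\sigma|\le R$, the condition $p\in B_T$ reads $\tau+|\sigma|^2/2\le o(1)$. By Theorem \ref{main}, the contributions of such points to $\mathcal N_T(k,\Omega_1),\dots,\mathcal N_T(k,\Omega_l)$ converge jointly to independent Poisson variables with means
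$$
|\Omega_i|\cdot c_0\int_{\tau\le-|\sigma|^2/2,\ |\tau|+|\sigma|\le R}e^{\delta\tau}\,d\tau\,d\sigma .
$$
These means tend to $|\Omega_i|$ as $R\to\infty$. Any other point of $\G y\cap B_T$ is counted with probability $\ll\sum_i\nu(\exp(D_T\Omega_i)P)\ll1/n_T$. By Lemma \ref{vol}(3), the probability that at least one of them is counted tends to zero when $T\to\infty$ and then $R\to\infty$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{palm}]
Let $\Omega_0\subset\fn$ be the ball of small radius $\e$ about $0$. Suppose that $\theta(p)=k\exp(D_T\xi)P$ with $k\in K$ and $\xi\in\Omega_0$. Then $\theta(p)=k_pP$, where $k_p=k\exp(D_T\xi)a'u\in K$, with $a'\in A$ and $u\in U$ tending to $e$. For bounded $\xi'\in\fn$, the element $\exp(-S_T\xi')a_T^{-1}ua_T\exp(S_T\xi')$ is within $O(e^{-c_*T/2})$ of $e$, by \eqref{usmall}. Hence
$$
k_p\exp(D_T\xi')P=k\exp(D_T\xi'')P,\qquad\xi''=\xi*_T(\xi'+o(1))=\xi'+O(\e)+o(1).
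$$
So for large $T$ the box $k_p\exp(D_T\Omega)P$ lies between the boxes $k\exp(D_T\Omega^\pm)P$. Here $\Omega^-\subset\Omega\subset\Omega^+$ are bounded sets depending only on $\Omega$ and $\e$, with boundaries of measure zero, and $|\Omega^\pm|\to|\Omega|$ as $\e\to0$.

Let $Z_T^\pm(k)$ be the number of points counted by $\mathcal N_T(k,\Omega_0)$ for which at least $j$ other points are counted by $\mathcal N_T(k,\Omega^\pm)$. By Fubini's theorem,
$$
\int_KZ_T^-\,dk\le\nu(\exp(D_T\Omega_0)P)\cdot\#\{p\in\G y\cap B_T:\ J_T(p)\ge j\}\le\int_KZ_T^+\,dk.
$$
We have $n_T\,\nu(\exp(D_T\Omega_0)P)\to|\Omega_0|$. Thus $\mathcal N_T(k,\Omega_0)$ converges in law, and its mean converges to the mean of the limit. So it is uniformly integrable, and the same holds for $Z_T^\pm\le\mathcal N_T(k,\Omega_0)$. By Theorem \ref{main0} and Mecke's formula for the Poisson process,
$$
\lim_{T\to\infty}\int_KZ_T^\pm\,dk=|\Omega_0|\sum_{i\ge j}e^{-|\Omega^\pm|}\frac{|\Omega^\pm|^i}{i!}.
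$$
Dividing by $|\Omega_0|$ and letting $\e\to0$ proves the corollary.
\end{proof}

\end{document}
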